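\documentclass[11pt]{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,xspace}
\usepackage[ruled,linesnumbered,vlined]{algorithm2e}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\nct}{\binom{[n]}{2}}
\newcommand{\opt}{\mathrm{OPT}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\mvd}{\textsc{Metric Violation Distance}\xspace}
\newcommand{\umvd}{\textsc{Ultrametric Violation Distance}\xspace}

\title{Fitting Metrics and Ultrametrics\\ within Four Times the Minimum Disagreements}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the \mvd problem, the input is a table $x$ of pairwise distances between $n$ points, and the task is to turn it into a metric by changing as few entries as possible. Cohen-Addad, Fan, Lee, and de Mesmay [\textit{FOCS}, 2022] gave an $O(\log n)$-approximation, which Bandyapadhyay et al.\ [2026] sharpened to $O(\log \opt)$. Whether a constant factor is achievable has remained open.

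We give a deterministic $4$-approximation. The algorithm is a single linear program: we prove that \emph{every} metric closest to $x$ in the $\ell_1$ norm differs from $x$ in at most $4\,\opt$ entries, and that the constant $4$ in this statement is the best possible. The guarantee persists when each distance is confined to a prescribed interval. It yields a $4$-approximation for \umvd, where the best ratio known was $5$, and a $12$-approximation for tree metrics. We also show that $\opt$ is within a constant factor of the maximum number of edge-disjoint violated triangles.
\end{abstract}

\section{Introduction}

Algorithms for clustering, nearest neighbor search and network design usually rely on their input distances satisfying the triangle inequality. We call $x\in\R_{\ge0}^{\nct}$ a \emph{metric} if $x(a,c)\le x(a,b)+x(b,c)$ for all distinct $a,b,c\in[n]$; zero distances are permitted. Measured distances often fail this requirement, and one then looks for a metric $y$ close to the data.

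When a few measurements may be wrong by an arbitrary amount, the natural notion of closeness is the number $\|x-y\|_0$ of pairs on which $x$ and $y$ disagree. Minimizing this number is NP-hard. By contrast, the total error $\|x-y\|_1$ can be minimized by linear programming~\cite{BDST08}. A standard objection to convex objectives is that they may spread the correction over a large part of the table~\cite{CFLM22,BLL26}. This paper shows that the $\ell_1$ objective never changes more than four times as many entries as necessary.

\paragraph*{Metric Violation Distance.}
Given $x\in\R_{\ge0}^{\nct}$, the \mvd problem asks for a metric $y$ minimizing $\|x-y\|_0$. We write $\opt$ for the minimum. The problem goes back to Gilbert and Jain~\cite{GJ17} and to Fan, Raichel, and Van Buskirk~\cite{FRV18}. The latter gave an $O(\opt^{1/3})$-approximation and an approximation-preserving reduction from \textsc{Vertex Cover}, which rules out ratios below $2$ under the Unique Games Conjecture~\cite{KR08}. Cohen-Addad, Fan, Lee, and de Mesmay~\cite{CFLM22} obtained the ratio $O(\log n)$ with a randomized pivot algorithm. Bandyapadhyay, Lochet, Lokshtanov, Saurabh, Sonar, Surianarayanan, and Xue~\cite{BLL26} recently reached $O(\log\opt)$ by running that algorithm on a linear kernel, and they record the existence of a constant-factor approximation as an open problem. Our main result solves it.

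\begin{theorem}\label{thm:mvd}
\mvd has a deterministic polynomial time $4$-approximation algorithm.
\end{theorem}

Theorem~\ref{thm:mvd} follows from a property of $\ell_1$ minimizers that also holds under side constraints. A \emph{box} is a set $\mathcal B=\{y: l_e\le y_e\le r_e\text{ for all }e\in\nct\}$, where $l_e\in[0,\infty)$ and $r_e\in[l_e,\infty]$.

\begin{theorem}\label{thm:l1}
Let $x\in\R_{\ge0}^{\nct}$, and let $y$ be any minimizer of $\|x-y\|_1$ among the metrics in a box $\mathcal B$. Then for every metric $y^*\in\mathcal B$,
\[
\|x-y\|_0\le 4\,\|x-y^*\|_0\qquad\text{and}\qquad \|y-y^*\|_0\le 4\,\|x-y^*\|_0 .
\]
\end{theorem}

The first inequality gives the ratio $4$ for \mvd, and also for its increase-only version~\cite{GJ17,FRV18} and its interval version~\cite{BLL26}. The second is a recovery guarantee: if an adversary corrupts $k$ entries of a metric, then $\ell_1$ minimization returns the original metric exactly on all but $4k$ entries. Our analysis is tight, no matter how ties between minimizers are broken.

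\begin{theorem}\label{thm:tight}
For every even $n\ge8$ there is an instance $x$ whose $\ell_1$-closest metric $y$ is unique and satisfies $\|x-y\|_0\ge(4-80/n)\,\opt$.
\end{theorem}

Theorem~\ref{thm:tight} concerns this algorithm only. We do not determine the best ratio achievable in polynomial time, which under the Unique Games Conjecture now lies between $2$ and $4$. We also do not match the $O(n^3)$ running time of the pivot algorithm.

\paragraph*{Ultrametric Violation Distance.}
A metric is an \emph{ultrametric} if $y(a,c)\le\max(y(a,b),y(b,c))$ for all distinct $a,b,c$. In \umvd the output must be an ultrametric. The first constant ratio for this problem was proved in~\cite{CFLM22}. Charikar and Gao~\cite{CG24} lowered it to $5$, and An, Kao, Lee, and Lee~\cite{AKLL25} obtained the same ratio deterministically. Our bound for general metrics improves on this special case as well.

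\begin{theorem}\label{thm:umvd}
\umvd has a deterministic polynomial time $4$-approximation algorithm. This remains true if the ultrametric is required to lie in a given box.
\end{theorem}

For fitting \emph{tree metrics} with minimum disagreements, Kipouridis~\cite{Kip23} showed that a ratio $\rho$ for ultrametrics implies a ratio $6\rho$, which gave $30$; see also~\cite{DKS26} for later work on this problem. A factor $2$ in his reduction is spent on enforcing box constraints, and Theorem~\ref{thm:umvd} handles these at no cost.

\begin{corollary}\label{cor:tree}
Fitting a tree metric with minimum disagreements has a deterministic polynomial time $12$-approximation algorithm.
\end{corollary}

\paragraph*{Violation distance and unbalanced triangles.}
A triangle, or more generally a cycle, is \emph{unbalanced} if one of its edges is longer than all the others together. Let $\tau^*$ be the minimum value of a fractional hitting set of the unbalanced triangles. The analysis of~\cite{CFLM22} shows that $\opt=O(\log n)\,\tau^*$. In work on property testing, Bao, Kannan, and Waingarten~\cite{BKW24} showed that there are $\Omega(\opt)$ unbalanced triangles, not necessarily disjoint. Tan and Teske~\cite{TT26} bounded $\opt$ by the number of edge-disjoint ones, up to a factor depending on the range of the distances. We obtain an absolute constant.

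\begin{theorem}\label{thm:triangles}
Every instance of \mvd satisfies $\tau^*\le\opt\le\frac{21}{2}\,\tau^*$. In particular, it contains at least $\opt/32$ edge-disjoint unbalanced triangles.
\end{theorem}

\subsection*{Challenges and New Techniques.}

\paragraph*{From pivoting to $\ell_1$ minimization.}
The pivot algorithm loses a logarithm because it may revise the same distance many times, and~\cite{CFLM22} shows that this loss really occurs. Algorithm~\ref{algo:mvd} chooses all the distances at once. It solves the $\ell_1$ metric nearness program of Brickell, Dhillon, Sra, and Tropp~\cite{BDST08}, which was considered as a heuristic for sparse repair in~\cite{GJ17}. Our contribution is its analysis.

\begin{algorithm}[t]
\textbf{Input:} $x\in\R_{\ge0}^{\nct}$ and a box $\mathcal B$ containing a metric (by default, $\mathcal B=\R_{\ge0}^{\nct}$)\;
Minimize $\sum_e \xi_e$ subject to $-\xi_e\le y_e-x_e\le \xi_e$ for all $e$, to $y\in\mathcal B$, and to $y(a,c)\le y(a,b)+y(b,c)$ for all distinct $a,b,c$\;
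\textbf{return} $y$
\caption{\textsc{MVD-LP}$(x,\mathcal B)$}
\label{algo:mvd}
\end{algorithm}

As in the study of decoding by linear programming~\cite{CT05}, we test the optimality of $y$ against the direction $\delta=y^*-y$. Moving along $\delta$ reduces the error on every pair where $y$ disagrees with $x$ but $y^*$ does not. If such pairs are very numerous, we hope for a contradiction. The obstacle is that their gains may be tiny compared with the losses on a few other pairs. We therefore prove that $\delta$ can be \emph{flattened}: some feasible direction $h$ has the same signs as $\delta$, has entries in $(-1,1)$, and its nonzero entries are on average at distance at least $1/4$ from the integers. A statement of a similar flavor is the theorem of Linial and Shoshani~\cite{LS25} that every poset has a directed cut containing half of its comparable pairs. We do not use it.

\paragraph*{Flattening via flips.}
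We take $h$ to be the Euclidean projection of $\frac12\sgn\delta$ onto a polytope of feasible directions. The Lagrange multipliers of this projection are weights on triples of points lying on a common geodesic. Since every pair of points has a distance, four points on a geodesic form a quadrilateral with two triangulations, and weight can be moved from one triangulation to the other. Multipliers of minimum norm then satisfy a quadratic inequality for every bipartition of the points. To exploit it, we place copies of the points on the circle $\R/\Z$ so that $h$ measures displacement, and we cut the circle into two intervals. Varying the length of the intervals gives an integral inequality for the distribution of the entries of $h$, from which the constant $1/4$ follows.

\paragraph{Roadmap.}
Section~\ref{sec:mvd} proves Theorems~\ref{thm:mvd}, \ref{thm:l1} and~\ref{thm:tight}, with the flattening argument in Section~\ref{sec:flat}. Section~\ref{sec:umvd} treats ultrametrics and tree metrics. Section~\ref{sec:triangles} proves Theorem~\ref{thm:triangles}.

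\section{A $4$-approximation for \mvd}\label{sec:mvd}

We begin with terminology. Let $V$ be a finite set. An \emph{arc} $ab$ is an ordered pair of distinct points of $V$, and a \emph{triple} $abc$ is an ordered triple of distinct points. The arcs $ab$ and $bc$ are the first and second \emph{short} arcs of $abc$, and $ac$ is its \emph{long} arc. The \emph{boundary} of $t=abc$ is the vector $\partial t=\mathbf 1_{ab}+\mathbf 1_{bc}-\mathbf 1_{ac}$, indexed by arcs. The \emph{slack} at $t$ of a function $h$ on arcs is
\[
h[t]=\ip{h}{\partial t}=h_{ab}+h_{bc}-h_{ac}.
\]
We regard a function on unordered pairs as a symmetric function on arcs. A metric $y$ then has $y[t]\ge0$ for all $t$, and we call $t$ \emph{tight} for $y$ if $y[t]=0$.

For distinct points $a,b,c,d$, the two triangulations of the quadrilateral $abcd$ have the same boundary:
\begin{equation}\label{eq:flip}
\partial(abc)+\partial(acd)=\mathbf 1_{ab}+\mathbf 1_{bc}+\mathbf 1_{cd}-\mathbf 1_{ad}=\partial(abd)+\partial(bcd).
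\end{equation}
A set $T$ of triples is \emph{closed} if, for all distinct $a,b,c,d$, it contains both $abc$ and $acd$ exactly when it contains both $abd$ and $bcd$. Two nonnegative slacks sum to zero only if both vanish, so~\eqref{eq:flip} gives the following.

\begin{observation}\label{obs:closed}
If $T$ is closed and $h[t]\ge0$ for all $t\in T$, then $\{t\in T:h[t]=0\}$ is closed. In particular, the tight triples of a metric form a closed set.
\end{observation}

The analysis rests on the next theorem, which we prove in Section~\ref{sec:flat}.

\begin{theorem}[Flattening]\label{thm:flat}
Let $T$ be a closed set of triples, and let $\delta$ be a real function on arcs with $\delta[t]\ge0$ for all $t\in T$. Then there is a function $h$ on arcs such that
\begin{enumerate}
\item $h[t]\ge0$ for all $t\in T$;
\item $\sgn h_e=\sgn\delta_e$ and $|h_e|<1$ for every arc $e$;
\item $\sum_e\min(|h_e|,1-|h_e|)\ge\frac14\|\delta\|_0$.
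\end{enumerate}
\end{theorem}

\begin{proof}[Proof of Theorems~\ref{thm:l1} and~\ref{thm:mvd}]
Let $T$ be the set of tight triples of $y$, and let $\delta=y^*-y$. For $t\in T$ we have $\delta[t]=y^*[t]\ge0$, so Theorem~\ref{thm:flat} provides a function $h$. Replace both $h_{ab}$ and $h_{ba}$ by their average. This preserves the three properties, because $T$ is invariant under $abc\mapsto cba$, the function $\delta$ is symmetric, and $u\mapsto\min(u,1-u)$ is concave. We may thus work with unordered pairs again. Set
\[
E=\{e:y_e\ne y^*_e\},\qquad B=\{e:x_e\ne y^*_e\}.
\]

For small $\varepsilon>0$, each coordinate of $y+\varepsilon h$ lies between those of $y$ and $y^*$, so $y+\varepsilon h\in\mathcal B$. It is also a metric: the triples of $T$ are covered by the first property, and all other triples have positive slack in $y$.

Compare the $\ell_1$ errors of $y+\varepsilon h$ and $y$. On a pair $e\in E\setminus B$ we have $x_e=y^*_e$, so the error drops by $\varepsilon|h_e|$. On a pair $e\in E\cap B$ it grows by at most $\varepsilon|h_e|$. Outside $E$ nothing changes. The optimality of $y$ therefore gives $\sum_{E\setminus B}|h_e|\le\sum_{E\cap B}|h_e|$. By the third property,
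\[
\frac{|E|}{4}\le\sum_{e\in E\setminus B}|h_e|+\sum_{e\in E\cap B}(1-|h_e|)\le|E\cap B|.
\]
Hence $\|y-y^*\|_0=|E|\le4|B|$. Moreover, $x$ and $y$ agree outside $E\cup B$, so
\[
\|x-y\|_0\le|E|+|B\setminus E|\le4|E\cap B|+|B\setminus E|\le4|B|.
\]
This proves Theorem~\ref{thm:l1}. Theorem~\ref{thm:mvd} follows by taking $y^*$ optimal, since Algorithm~\ref{algo:mvd} solves a linear program of polynomial size.
\end{proof}

Before proving Theorem~\ref{thm:flat}, we give the matching example.

\begin{proof}[Proof of Theorem~\ref{thm:tight}]
Let $n=2k$. For each $1\le i<j\le k$ with $2\le j-i\le k-2$, form a quadrilateral with three \emph{light} pairs $\{i,j\}$, $\{j,i+k\}$, $\{i+k,j+k\}$ and one \emph{heavy} pair $\{i,j+k\}$. There are $q=k(k-3)/2$ quadrilaterals. They are edge-disjoint, because the residues modulo $k$ of any of the four pairs determine $\{i,j\}$. None of them contains a pair $\{a,a+1\}$ or the pair $\{1,n\}$. Set $x=1$ on light pairs, $x=n$ on heavy pairs, and $x(a,b)=|a-b|$ on all other pairs.

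In a metric, the heavy pair of a quadrilateral is no longer than the three light pairs together. So every metric has $\ell_1$ error at least $n-3$ on each quadrilateral. The line metric $|a-b|$ has error exactly $n-3$ on each of them and no error elsewhere. Consequently every minimizer $y$ agrees with $x$ outside the quadrilaterals. In particular $y(a,a+1)=1$ for all $a$ and $y(1,n)=n-1$, which forces $y$ to be the line metric.

The line metric disagrees with $x$ on $4q=2k(k-3)$ pairs. The metric with all distances equal to $1$ agrees with $x$ on the light pairs, so $\opt\le\binom n2-3q=k(k+7)/2$. The ratio is at least $4(k-3)/(k+7)\ge4-80/n$.
\end{proof}

\subsection{Flattening a Direction -- Proof of Theorem~\ref{thm:flat}}\label{sec:flat}

\paragraph{Reduced weightings.}
A \emph{weighting} of $T$ is a nonnegative function $\lambda$ on triples that vanishes outside $T$. Its boundary is $\partial\lambda=\sum_t\lambda_t\,\partial t$, so that $\ip{\partial\lambda}{h}=\sum_t\lambda_t\,h[t]$. We call $\lambda$ \emph{reduced} if it minimizes $\sum_t\lambda_t^2$ among the weightings of $T$ with the same boundary. Every weighting can be replaced by a reduced one. For distinct points $a,b,c,d$, write
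\[
X(a,b,c,d)=\lambda_{abc}\lambda_{acd}+\lambda_{abd}\lambda_{bcd}.
\]

\begin{lemma}\label{lem:exchange}
Let $\lambda$ be a reduced weighting of a closed set $T$. For all distinct $a,b,c,d$,
\begin{align}
X(a,b,c,d)&\le\lambda_{abc}\lambda_{bcd}+\lambda_{abd}\lambda_{acd},\label{eq:ex1}\\
X(a,b,c,d)&\le\lambda_{abc}\lambda_{abd}+\lambda_{acd}\lambda_{bcd}.\label{eq:ex2}
\end{align}
\end{lemma}

\begin{proof}
Let $p=\lambda_{abc}$ and $p'=\lambda_{acd}$, and let $q,q'$ be $\lambda_{abd},\lambda_{bcd}$ in either order. Suppose that $p>q$ and $p'>q'$. Then $abc,acd\in T$, and hence $abd,bcd\in T$. Subtract a small $\varepsilon>0$ from $p,p'$ and add it to $q,q'$. By~\eqref{eq:flip} the boundary is unchanged, while the sum of squares decreases, a contradiction. The case $p<q$ and $p'<q'$ is excluded in the same way. Thus $(p-q)(p'-q')\le0$, that is, $pp'+qq'\le pq'+qp'$. The two orders of $q,q'$ give the two inequalities.
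\end{proof}

Given $S\subseteq V$, let $\lambda^{(i)}$ be the restriction of $\lambda$ to the triples having exactly $i$ points in $S$. An arc is \emph{cut} if $S$ separates its endpoints, that is, if exactly one of them is in $S$.

\begin{lemma}\label{lem:cut}
If $\lambda$ is a reduced weighting of a closed set, then $\ip{\partial\lambda^{(2)}}{\partial\lambda^{(1)}}\ge0$ for every $S\subseteq V$.
\end{lemma}

\begin{proof}
Call an unordered pair $\{t,t'\}$ of triples \emph{mixed} if one of them has two points in $S$ and the other has one. The inner product is the sum of $\lambda_t\lambda_{t'}\ip{\partial t}{\partial t'}$ over the mixed pairs. The triples of a mixed pair have different point sets, so they share at most one arc. If they share one, then $\ip{\partial t}{\partial t'}$ is $-1$ when this arc is long in exactly one of them, and $+1$ otherwise. Note also that two triples sharing an arc form a mixed pair exactly when the arc is cut and $S$ separates the two remaining points.

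The pairs with coefficient $-1$ have the form $\{abc,acd\}$ or $\{abd,bcd\}$ with $a,b,c,d$ distinct. In both forms, the pair is mixed exactly when
\begin{equation}\label{eq:sep}
S\text{ separates $a$ from $c$, and $b$ from $d$.}
\end{equation}
So the negative terms add up to $-\sum X(a,b,c,d)$, summed over the quadruples satisfying~\eqref{eq:sep}. We charge each such quadruple to two mixed pairs with coefficient $+1$.
\begin{itemize}
\item If $a$ and $b$ are on the same side, then $S$ separates $b$ from $c$ and $a$ from $d$. We charge $\{abc,bcd\}$ and $\{abd,acd\}$, which pay for $X(a,b,c,d)$ by~\eqref{eq:ex1}.
\item Otherwise $S$ separates $a$ from $b$ and $c$ from $d$. We charge $\{abc,abd\}$ and $\{acd,bcd\}$, which pay for it by~\eqref{eq:ex2}.
\end{itemize}
It remains to see that no pair is charged twice. The roles of the shared arc (first, second or long) in the two triples tell us which of the four forms a charged pair has. The pair then determines the quadruple up to exchanging the two points outside the shared arc. These two points are on opposite sides of $S$, and exactly one of them is $a$ or $c$. Hence at most one of the two orders satisfies~\eqref{eq:sep}.
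\end{proof}

\paragraph{The flat direction.}
Fix $T$ and $\delta$ as in Theorem~\ref{thm:flat}. We may assume $\delta\ne0$. Let $\psi=\sgn\delta$, and consider the polytope
\[
Q=\{h:\ h[t]\ge0\text{ for all }t\in T,\ \text{ and $h_e$ lies between $0$ and $\psi_e$ for every arc $e$}\},
\]
which contains $0$. We define $h$ to be the point of $Q$ closest to $\psi/2$ in the Euclidean norm. It satisfies the first property of the theorem. It is also rational, being the orthogonal projection of a rational point onto the affine hull of a face of a rational polytope.

Let $T_0=\{t\in T:h[t]=0\}$, which is closed by Observation~\ref{obs:closed}. By the Karush--Kuhn--Tucker conditions for minimizing $\frac12\|h-\psi/2\|_2^2$ over $Q$, there is a weighting $\mu$ of $T_0$ whose boundary $\sigma=\partial\mu$ satisfies, on every arc with $\psi_e\neq0$,
\begin{equation}\label{eq:kkt}
\sigma_e=h_e-\tfrac12\psi_e\ \text{ if }0<|h_e|<1,\qquad
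\psi_e\sigma_e\ge\tfrac12\ \text{ if }|h_e|=1,\qquad
\psi_e\sigma_e\le-\tfrac12\ \text{ if }h_e=0.
\end{equation}
In particular, writing $\{u\}=u-\lfloor u\rfloor$ for the fractional part,
\begin{equation}\label{eq:saw}
\sigma_e=\{h_e\}-\tfrac12\qquad\text{whenever }h_e\notin\Z.
\end{equation}

\paragraph{Lifting to the circle.}
Let $M$ be a positive even integer such that $Mh$ is integral, and let $Z=\{0,\frac1M,\dots,\frac{M-1}{M}\}$. We work on the point set $\hat V=V\times Z$, and call $\theta$ the \emph{position} of the point $(a,\theta)$. A \emph{lift} of an arc $ab$ is an arc from $(a,\theta)$ to $(b,\theta')$ with $\theta'\equiv\theta+h_{ab}\pmod 1$. We extend $h$, $\delta$ and $\sigma$ to $\hat V$ by giving each lift the value of the arc below it, and all other arcs the value $0$.

Let $\hat T$ be the set of triples of $\hat V$ that project to a triple of $T_0$ and whose three arcs are lifts. Since $h[t]=0$ on $T_0$, each $t\in T_0$ has $M$ triples of $\hat T$ above it, and each lift of an arc of $t$ belongs to exactly one of them.

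The set $\hat T$ is closed. Indeed, let $\hat a,\hat b,\hat c,\hat d$ be distinct points above $a,b,c,d$, and suppose that $\hat a\hat b\hat c$ and $\hat a\hat c\hat d$ are in $\hat T$. Then $b\ne d$, since only one lift of $ab$ starts at $\hat a$. So $a,b,c,d$ are distinct and $abd,bcd\in T_0$. The only new arc, $\hat b\hat d$, is a lift because $h_{bd}=h_{bc}+h_{cd}$. Conversely, suppose that $\hat a\hat b\hat d$ and $\hat b\hat c\hat d$ are in $\hat T$. Then $a\ne c$, since only one lift of $ad$ ends at $\hat d$. So $abc,acd\in T_0$, and $\hat a\hat c$ is a lift because $h_{ac}=h_{ab}+h_{bc}$.

Giving weight $\mu_t$ to every triple of $\hat T$ above $t$ produces a weighting of $\hat T$ with boundary $\sigma$. From now on, $\lambda$ denotes a reduced weighting of $\hat T$ with $\partial\lambda=\sigma$.

For $s\in Z$ with $0<s\le\frac12$, let $S$ be the set of points with position less than $s$, and let $C$ be the set of lifts cut by $S$. We measure each position from the center of its own side:
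\[
\varphi(\theta)=\begin{cases}\theta-\frac12\left(s-\frac1M\right)&\text{if }\theta<s,\\[2pt]
\theta-\frac12\left(s-\frac1M\right)-\frac12&\text{if }\theta\ge s.\end{cases}
\]
For $u\in\hat V$, let $\theta_u$ be its position and write $\varphi(u)=\varphi(\theta_u)$.

\begin{lemma}\label{lem:corr}
We have $\sum_{uv\in C}\varphi(u)\varphi(v)\ge0$. Moreover, if $s=1/M$, then $\partial\lambda^{(2)}$ vanishes on $C$.
\end{lemma}

\begin{proof}
Let $uv\in C$. Its endpoints have different positions, so $h_{uv}\notin\Z$. The fractional part $\{h_{uv}\}$ equals $\theta_v-\theta_u$ if $u\in S$, and $\theta_v-\theta_u+1$ if $v\in S$. In both cases,~\eqref{eq:saw} gives $\sigma_{uv}=\varphi(v)-\varphi(u)$. Split this into the contributions of the endpoint inside $S$ and the endpoint outside $S$:
\[
(\alpha_{uv},\beta_{uv})=\begin{cases}(-\varphi(u),\ \varphi(v))&\text{if }u\in S,\\ (\varphi(v),\ -\varphi(u))&\text{if }v\in S.\end{cases}
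\]
Set $\alpha=\beta=0$ outside $C$. For $i=1,2$, let $D_i$ be equal to $\partial\lambda^{(i)}$ on $C$ and to $0$ elsewhere. Only triples meeting both sides contain cut arcs, so $D_2+D_1=\alpha+\beta$.

Suppose that $t\in\hat T$ has exactly one point $w$ outside $S$. On each arc $uv$ of $t$ we have $\beta_{uv}=g(v)-g(u)$, where $g(w)=\varphi(w)$ and $g=0$ on $S$. Hence $\beta[t]=0$. Summing over these triples gives $\ip{D_2}{\beta}=0$. Symmetrically, $\ip{D_1}{\alpha}=0$.

Next, $\partial\lambda^{(2)}$ vanishes on arcs with no endpoint in $S$, and $\partial\lambda^{(1)}$ vanishes on arcs with both endpoints in $S$. So $\ip{D_2}{D_1}=\ip{\partial\lambda^{(2)}}{\partial\lambda^{(1)}}$, which is nonnegative by Lemma~\ref{lem:cut}. Therefore
\[
-\|D_2-\alpha\|_2^2=\ip{D_2-\alpha}{D_1-\beta}=\ip{D_2}{D_1}+\ip{\alpha}{\beta}\ge\ip{\alpha}{\beta}=-\sum_{uv\in C}\varphi(u)\varphi(v).
\]
This proves the first claim. If $s=1/M$, then $\varphi=0$ on $S$, so $\alpha=0$ and the same inequality gives $D_2=0$.
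\end{proof}

We first apply this lemma with the smallest value of $s$, and obtain the second property of Theorem~\ref{thm:flat}.

\begin{lemma}\label{lem:interior}
Every arc $e$ of $V$ with $\delta_e\ne0$ satisfies $0<|h_e|<1$.
\end{lemma}

\begin{proof}
Take $s=1/M$, so that $S=V\times\{0\}$. The lifts with both endpoints in $S$ correspond bijectively to the arcs $e$ of $V$ with $h_e\in\Z$. Let $\lambda'=\lambda^{(2)}+\lambda^{(3)}$. By Lemma~\ref{lem:corr}, $\partial\lambda'$ equals $\sigma$ on these lifts and vanishes on all other arcs. Pairing $\partial\lambda'$ with $h$ and with $\delta$ gives
\[
\sum_{e:\,h_e\in\Z}\sigma_eh_e=\sum_t\lambda'_t\,h[t]=0,\qquad
\sum_{e:\,h_e\in\Z}\sigma_e\delta_e=\sum_t\lambda'_t\,\delta[t]\ge0,
\]
where $e$ ranges over arcs of $V$. By~\eqref{eq:kkt}, each arc with $|h_e|=1$ contributes a positive amount to the first sum, and the other arcs contribute zero. So there is no arc with $|h_e|=1$. In the second sum, each arc with $h_e=0$ and $\delta_e\ne0$ then contributes a negative amount, and the other arcs contribute zero. So there is no such arc either.
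\end{proof}

In the rest of this section, sums over $e$ range over the $N=\|\delta\|_0$ arcs of $V$ with $\delta_e\ne0$. For these arcs, let $L_e=\min(|h_e|,1-|h_e|)$, which lies in $(0,\frac12]$ by Lemma~\ref{lem:interior}. The other values of $s$ constrain the distribution of the numbers $L_e$.

\begin{lemma}\label{lem:moments}
Let $s\in(0,\frac12]$ and $m_e=\min(L_e,s)$. Then $\sum_e(3m_e^2-2m_e^3)\ge3s(1-s)\sum_em_e$.
\end{lemma}

\begin{proof}
By continuity we may assume that $s$ is rational, and we choose $M$ so that $s\in Z$. We evaluate the sum in Lemma~\ref{lem:corr}. Arcs with $\delta_e=0$ have $h_e=0$, so their lifts are not cut. Fix any other arc $e$, and write $L=L_e$ and $m=m_e$. Ignoring directions, the $M$ lifts of $e$ join the positions $\theta$ and $\theta+L\pmod1$, with one lift for each $\theta\in Z$.

Consider first the cut lifts with $\theta<s$. They are given by $s-m\le\theta<s$, and they satisfy $\varphi(\theta+L)=\varphi(\theta)+L-\frac12$. The values $\varphi(\theta)$ form an arithmetic progression with $Mm$ terms and step $1/M$. Its mean is $(s-m)/2$ and its variance is $(m^2-M^{-2})/12$. These lifts therefore contribute
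\[
Mm\left(\frac{m^2-M^{-2}}{12}+\frac{s-m}{2}\Big(\frac{s-m}{2}+L-\frac12\Big)\right).
\]
Either $m=s$ or $m=L$, so we may replace $L$ by $m$ in this expression. It then equals
\[
\frac{M}{12}\left(3m^2-2m^3-3s(1-s)m-\frac{m}{M^2}\right).
\]
The reflection $\theta\mapsto s-\frac1M-\theta\pmod 1$ preserves both sides of the cut and negates $\varphi$. It exchanges the pairs of positions just considered with those of the remaining cut lifts of $e$, which thus contribute the same amount. Summing over $e$ and applying Lemma~\ref{lem:corr} proves the claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:flat}]
Only the third property remains. Let $F(s)=\sum_e\min(L_e,s)$ and $v(s)=s(1-s)$. We must show that $F(\frac12)\ge N/4$. Since $3m^2-2m^3=6\int_0^mv(r)\,dr$, and $F'(r)$ counts the arcs with $L_e>r$ for almost every $r$, integration by parts gives
\[
\sum_e(3m_e^2-2m_e^3)=6\int_0^sv(r)F'(r)\,dr=6\,v(s)F(s)-6\int_0^sv'(r)F(r)\,dr.
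\]
Lemma~\ref{lem:moments} thus reads $v(s)F(s)\ge2\int_0^sv'(r)F(r)\,dr$. The function $Nv$ satisfies this relation with equality, so $G=F-Nv$ satisfies
\begin{equation}\label{eq:gronwall}
v(s)G(s)\ge2\int_0^s(1-2r)\,G(r)\,dr\qquad\text{for all }s\in(0,\tfrac12].
\end{equation}
For $0<s\le\min_eL_e$ we have $G(s)=Ns^2>0$. If $G$ had a zero in $(0,\frac12]$, then at its first zero the left side of~\eqref{eq:gronwall} would vanish while the right side would be positive. Hence $G(\frac12)>0$, which means that $F(\frac12)>N/4$.
\end{proof}

\section{A $4$-approximation for \umvd}\label{sec:umvd}

Cohen-Addad, Fan, Lee, and de Mesmay~\cite{CFLM22} reduce \umvd to \mvd by spacing the distances exponentially. We use their reduction and check that it respects box constraints.

\begin{proof}[Proof of Theorem~\ref{thm:umvd}]
Let $\mathcal B$ be the box, with bounds $l,r$, and let $u^*$ be an ultrametric in $\mathcal B$ with the fewest disagreements. Let $w_1<\dots<w_K$ be the distinct finite values occurring in $x$, $l$ and $r$. Applying a nondecreasing nonnegative function to the distances preserves ultrametrics. We may therefore round every distance of $u^*$ down to one of the $w_i$. This keeps $u^*$ in $\mathcal B$ and creates no disagreement. We may then replace the infinite upper bounds by $w_K$.

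Define $x'$ and $\mathcal B'$ by replacing each value $w_i$ with $n^i$. These numbers have $O(n^2\log n)$ bits. The same replacement turns $u^*$ into a metric in $\mathcal B'$. By Theorem~\ref{thm:l1}, the output $y$ of \textsc{MVD-LP}$(x',\mathcal B')$ satisfies $\|x'-y\|_0\le4\|x-u^*\|_0$.

We convert $y$ into an ultrametric $u$ by setting
\[
\kappa(a,b)=\min_{P}\ \max_{e\in P}\ \lceil\log_ny_e\rceil\in[K],\qquad u(a,b)=w_{\kappa(a,b)},
\]
where $P$ ranges over the simple paths from $a$ to $b$ in the complete graph. Bottleneck distances form an ultrametric and can be computed in polynomial time. If $y_e\le n^i$, then the one-edge path shows that $\kappa_e\le i$. On the other hand, the triangle inequality along an optimal path gives $y_e\le(n-1)n^{\kappa_e}<n^{\kappa_e+1}$, so $y_e\ge n^i$ implies $\kappa_e\ge i$. It follows that $u\in\mathcal B$, and that $u_e=x_e$ whenever $y_e=x'_e$. Hence $\|x-u\|_0\le4\|x-u^*\|_0$.
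\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:tree}]
In the \emph{constrained} ultrametric problem, one is also given numbers $H$ and $(l_a)_{a\in[n]}$, and the ultrametric must satisfy $\max(l_a,l_b)\le u(a,b)\le H$ for all pairs. Building on Agarwala et al.~\cite{ABFPT99}, Kipouridis~\cite[Section~2.1 and Appendix~A]{Kip23} gives a deterministic polynomial time reduction that turns a $\rho$-approximation for this problem into a $3\rho$-approximation for tree metrics, both under the $\ell_0$ objective. The constraints form a box, so Theorem~\ref{thm:umvd} allows $\rho=4$.
\end{proof}

\section{Constant-factor bound from unbalanced triangles}\label{sec:triangles}

This section proves Theorem~\ref{thm:triangles} by applying Lemma~\ref{lem:exchange} to the dual of the $\ell_1$ program itself. We assume $n\ge3$.

\paragraph{Removing degeneracies.}
The value $\opt$ is the minimum size of a set of edges meeting every unbalanced cycle~\cite{FRV18}. Indeed, every repair changes an edge of each such cycle. Conversely, given such a set, we can assign the length $\max_ex_e$ to its edges and take shortest path distances, which leaves all other edges unchanged. Adding a small enough $\varepsilon>0$ to all distances does not change the set of unbalanced cycles, and so preserves $\opt$ and $\tau^*$. We may thus assume that $x_e\ge\varepsilon$ for all $e$ and that $x[t]\ne0$ for every triple $t$.

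Let $y$ be an $\ell_1$-closest metric to $x$. All its distances are at least $\varepsilon$, since otherwise the metric $\max(y,\varepsilon)$ would be closer.

\paragraph{The dual solution.}
In the rest of the section, $e$ ranges over arcs. Let $E=\{e:y_e\ne x_e\}$, so that $|E|\ge2\,\opt$. If a function on arcs has nonnegative slack at all triples, then averaging it with its reversal gives a metric whose $\ell_1$ distance to $x$ is no larger. (Nonnegativity holds because a symmetric $g$ satisfies $2g_{bc}=g[abc]+g[acb]$.) So $y$ is optimal among all such functions. By linear programming duality, there is a weighting $\lambda$ of the tight triples of $y$ whose boundary $\sigma=\partial\lambda$ satisfies
\[
|\sigma_e|\le1\ \text{ for all }e,\qquad\sigma_e=\sgn(y_e-x_e)\ \text{ for }e\in E.
\]
We take $\lambda$ reduced. Let $p_e$ and $q_e$ be the total weights of the triples in which $e$ is short and long, respectively. Then $\sigma_e=p_e-q_e$. Let $c_e=p_e+q_e$. The next lemma says that there is little cancellation between $p$ and $q$.

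\begin{lemma}\label{lem:cancel}
$\sum_ec_e^2\le3\sum_e\sigma_e^2$.
\end{lemma}

\begin{proof}
Since the distances are positive, two different tight triples on the same three points are reversals of each other, and they share no arc. Hence $\sum_ep_eq_e=\sum X(a,b,c,d)$, summed over all quadruples of distinct points. If $X(a,b,c,d)>0$, then $abc$, $acd$, $abd$ and $bcd$ are all tight.

Adding~\eqref{eq:ex1} and~\eqref{eq:ex2} bounds $2X(a,b,c,d)$ by four products $\lambda_t\lambda_{t'}$. In each of them, $t\ne t'$ share an arc that is short in both or long in both. As in the proof of Lemma~\ref{lem:cut}, the pair $\{t,t'\}$ determines the quadruple up to exchanging two points. Since the distances are positive, at most one of the two orders has all four triples tight. So each unordered pair is used at most once, and
\[
2\sum_ep_eq_e\le\frac12\sum_e(p_e^2+q_e^2).
\]
The lemma follows from the identity $3\sigma_e^2-c_e^2=2(p_e^2+q_e^2-4p_eq_e)$.
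\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:triangles}]
Every repair hits all unbalanced triangles, so $\tau^*\le\opt$. For the upper bound, let $z$ be an optimal fractional hitting set, viewed as a symmetric function on arcs. Then $0\le z_e\le1$ and $\sum_ez_e=2\tau^*$.

For $e\in E$, let $u_e=\min(p_e,q_e)$, so that $c_e=1+2u_e$. Say that a triple \emph{opposes} an arc $e\in E$ if $e$ is its long arc and $y_e>x_e$, or if $e$ is one of its short arcs and $y_e<x_e$. The triples opposing $e$ have total weight $u_e$, and the other triples containing $e$ have total weight $1+u_e$. A tight triple $t$ that opposes none of its arcs satisfies $x[t]\le y[t]=0$, hence $x[t]<0$. It is then an unbalanced triangle, and $z$ sums to at least $1$ on its arcs. Therefore
\[
\frac13\sum_ec_e=\sum_t\lambda_t\le\sum_{e\in E}\big(u_e+z_e(1+u_e)\big)+\sum_{e\notin E}z_ec_e.
\]
Multiply by $3$, move all terms to the right, and add the quantity $\frac14\sum_e(3\sigma_e^2-c_e^2)$, which is nonnegative by Lemma~\ref{lem:cancel}. We get
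\[
0\le\sum_{e\in E}\Big(-\frac12+3z_e+3z_eu_e-u_e^2\Big)+\sum_{e\notin E}\Big((3z_e-1)c_e+\frac{3\sigma_e^2-c_e^2}{4}\Big).
\]
Since $3z_eu_e-u_e^2\le\frac94z_e^2\le\frac94z_e$, each term of the first sum is at most $\frac{21}{4}z_e-\frac12$. Each term of the second sum is an affine function of $z_e$. At $z_e=0$ it is at most $0$, because $\sigma_e^2\le|\sigma_e|\le c_e$. At $z_e=1$ it is at most $2c_e+\frac34-\frac14c_e^2\le\frac{19}{4}$. So it is at most $\frac{19}{4}z_e$. Altogether,
\[
\opt\le\frac{|E|}{2}\le\frac{21}{4}\sum_ez_e=\frac{21}{2}\,\tau^*.
\]
Finally, take a maximal family of edge-disjoint unbalanced triangles, and let $\nu$ be its size. Its edges hit every unbalanced triangle, so $\tau^*\le3\nu$ and $\opt\le32\nu$.
\end{proof}

\begin{thebibliography}{CFLM22}

\bibitem[ABF+99]{ABFPT99}
R.~Agarwala, V.~Bafna, M.~Farach, M.~Paterson, and M.~Thorup.
On the approximability of numerical taxonomy (fitting distances by tree metrics).
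\emph{SIAM J. Comput.}, 28(3), 1999.

\bibitem[AKLL25]{AKLL25}
H.-C.~An, M.-J.~Kao, C.~Lee, and M.-T.~Lee.
Handling LP-based rounding for hierarchical clustering and fitting distances by ultrametrics.
In \emph{FOCS}, 2025.

\bibitem[BDST08]{BDST08}
J.~Brickell, I.~S.~Dhillon, S.~Sra, and J.~A.~Tropp.
The metric nearness problem.
\emph{SIAM J. Matrix Anal. Appl.}, 30(1), 2008.

\bibitem[BKW24]{BKW24}
Y.~Bao, S.~Kannan, and E.~Waingarten.
Nearly tight bounds on testing of metric properties.
arXiv:2411.08989, 2024.

\bibitem[BLL+26]{BLL26}
S.~Bandyapadhyay, W.~Lochet, D.~Lokshtanov, S.~Saurabh, C.~Sonar, V.~Surianarayanan, and J.~Xue.
How to fix a broken metric: A linear kernel, tight bounds, and tree metrics.
arXiv:2610.07690, 2026.

\bibitem[CFLM22]{CFLM22}
V.~Cohen-Addad, C.~Fan, E.~Lee, and A.~de~Mesmay.
Fitting metrics and ultrametrics with minimum disagreements.
In \emph{FOCS}, 2022. arXiv:2208.13920. Journal version in \emph{SIAM J. Comput.}, 2025.

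\bibitem[CG24]{CG24}
M.~Charikar and R.~Gao.
Improved approximations for ultrametric violation distance.
In \emph{SODA}, 2024. arXiv:2311.04533.

\bibitem[CT05]{CT05}
E.~J.~Cand\`es and T.~Tao.
Decoding by linear programming.
\emph{IEEE Trans. Inform. Theory}, 51(12), 2005.

\bibitem[DKS26]{DKS26}
D.~Das, E.~Kipouridis, and J.~Spoerhase.
Tree violation distance under constraints.
In \emph{SOSA}, pages 355--364, 2026.

\bibitem[FRV18]{FRV18}
C.~Fan, B.~Raichel, and G.~Van~Buskirk.
Metric violation distance: Hardness and approximation.
In \emph{SODA}, 2018.

\bibitem[GJ17]{GJ17}
A.~C.~Gilbert and L.~Jain.
If it ain't broke, don't fix it: Sparse metric repair.
In \emph{Allerton}, 2017. arXiv:1710.10655.

\bibitem[Kip23]{Kip23}
E.~Kipouridis.
Fitting tree metrics with minimum disagreements.
In \emph{ESA}, 2023. arXiv:2307.16066.

\bibitem[KR08]{KR08}
S.~Khot and O.~Regev.
Vertex cover might be hard to approximate to within $2-\varepsilon$.
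\emph{J. Comput. System Sci.}, 74(3), 2008.

\bibitem[LS25]{LS25}
N.~Linial and O.~Shoshani.
Every poset has a large cut.
arXiv:2507.12077, 2025.

\bibitem[TT26]{TT26}
Z.~Tan and T.~Teske.
Metric testing: A characterization of one-sided testability.
arXiv:2611.01346, 2026.

\end{thebibliography}

\end{document}
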